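\documentclass{amsart}

\usepackage{amsfonts, amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\pr}{pr}

\title{Algebraic independence in the Frobenius matrix of an ordinary K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

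\begin{abstract}
We prove lower bounds for the number of algebraically independent entries in the crystalline Frobenius matrix of a K3 surface over a number field at an ordinary place. For abelian varieties of spin type or of signature $(N-1,1)$ the corresponding bounds tend to infinity with the dimension.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety over a number field $K$, with good reduction at a place $v$ above $p$. The Frobenius map of the reduction acts on $H^*_{dR}(X/K)\otimes K_v$, so a basis of the de Rham cohomology over $K$ turns it into a matrix of $p$-adic numbers. The characteristic polynomial of this matrix has rational coefficients. The entries themselves are examples of Andr\'e's $p$-adic periods. Ancona and Fr\u{a}\c{t}il\u{a} \cite{af} bound the transcendence degree of such periods from above, and their $p$-adic analogue of Grothendieck's period conjecture predicts that all algebraic relations among them come from geometry.

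Lower bounds are much harder to obtain. For varieties with complex multiplication one can often express the entries through the $p$-adic Gamma function \cite{coleman, ogus}. The transcendence theorems of Bertrand \cite{bertrand} and Andr\'e \cite{andreG}, which are $p$-adic relatives of results of Schneider and Chudnovsky \cite{chud}, concern elliptic curves at multiplicative places. We know of no lower bound in the literature for a general K3 surface at an ordinary place, although this is the typical situation.\footnote{After a finite extension of $K$ the ordinary places have density one \cite{bz}.}

We prove such a bound here. For $h\geq 1$ put $k=\lfloor h/2\rfloor$, $b=4^{-k}\binom{2k}{k}$ and
\begin{equation}\label{beta}
\beta(h)=\begin{cases} 1/b & h\text{ odd},\\ 1/b-b & h\text{ even},\end{cases}
\end{equation}
so that $\beta(h)\sim\sqrt{\pi h/2}$. Let $X$ be a K3 surface whose transcendental lattice has rank $m$ and has no Hodge endomorphisms other than scalars. Let $v$ be \emph{any} place of good ordinary reduction, and write $22-2t$ for the geometric Picard number of the reduction. Theorem \ref{k3} says that at least
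$$\beta\big(\min\{t,\lfloor (m-1)/2\rfloor\}\big)$$
entries of the Frobenius matrix on $H^2$ are algebraically independent over $\Q$. In particular the matrix always has a transcendental entry. If the geometric Picard number of $X$ is at most $7$ then, after a finite extension of $K$, it has \emph{four} algebraically independent entries at a set of places of density one. The same bound holds for abelian varieties of spin type in any dimension (Theorem \ref{spin}). For abelian varieties of signature $(N-1,1)$ we obtain a bound that is linear in the dimension (Theorem \ref{unitary}). These results fall short of the period conjecture, which predicts transcendence degree $200$ when $m=21$ and $t=10$.

The proof has two parts. First we show that a sum of eigenspaces of Frobenius must have a large field of definition if it meets the Hodge filtration, on average over its conjugates, in almost half of its dimension. This uses an auxiliary function that is made small by the box principle, as in Waldschmidt \cite{wald}, together with Philippon's zero estimate \cite{phil} and the arithmetic Nullstellensatz of \cite{dks}. An abelian subvariety of the reduction takes over the role that a lattice of periods has in complex transcendence proofs.\footnote{We claim no priority for inequalities of this general shape, which also make sense for complex periods. The version that we need is proved in full.} Second, we find suitable sums of eigenspaces in the Kuga-Satake variety. At an ordinary place its Frobenius eigenvalues form the vertices of a cube. We take a Hamming ball in this cube, because such a ball has a small boundary.

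\section{Preliminaries}

We fix embeddings $\Qb\subset\Qp$ and $\Qb\subset\mathbb{C}$. Every number field $K\subset\Qb$ then has a distinguished place $v$ above $p$, and a bar over a variety denotes its reduction at $v$. For an abelian variety $A$ we write $\End(A)$ for the $\Q$-algebra of its geometric endomorphisms. We enlarge $K$ whenever this is needed to define endomorphisms or subvarieties.

Let $H$ be a vector space over $\Qb$. The \emph{transcendence degree} of a finite collection of subspaces of $H\otimes\Qp$ is that of the field generated by the coordinates of their reduced echelon bases, taken with respect to any basis of $H$.

We use two results from transcendence theory. The first is a special case of \cite[Th\'eor\`eme 2.1]{phil}.

\begin{theorem}\label{zero}
Let $G$ be a connected commutative algebraic group of dimension $d$ over $\mathbb{C}$, with a fixed embedding in a projective space. Let $\Sigma\subset G$ be a finite subgroup and $\Lambda\subset\Lie G$ a subspace. Suppose that a form of degree $\Delta$ is not identically zero on $G$, but that all its derivatives along $\Lambda$ of order at most $dT$ vanish on $\Sigma$. Then there is a connected algebraic subgroup $G'\neq G$ such that
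$$T^{\nu}\cdot|\Sigma/(\Sigma\cap G')|\cdot\deg G'\leq c\,\Delta^{d-\dim G'},\qquad \nu=\dim\Lambda/(\Lambda\cap\Lie G').$$
The constant $c$ depends only on the embedded group.
\end{theorem}

The second follows from \cite[Theorem 0.1]{dks}.

\begin{theorem}\label{nss}
Let $Y\subset\mathbb{A}^l$ be a closed subvariety over $\Q$ of pure dimension $r$, and let $\eta\geq\Delta\geq1$. Suppose that $Q_0,\dots,Q_r\in\Z[X_1,\dots,X_l]$ have degree at most $\Delta$, coefficients bounded by $\exp(\eta)$, and no common zero on $Y$. Then some $\Z[X]$-linear combination of the $Q_i$ agrees on $Y$ with a non-zero integer $\alpha$, where $\log|\alpha|\leq c\,\Delta^r\eta$ and $c$ depends only on $Y$.
\end{theorem}

It will be applied in the following form.

\begin{lemma}\label{liouville}
Let $\theta\in\Qp^{\,l}$ have $p$-integral coordinates, which generate a field of transcendence degree $r$. Let $Y_0$ be the Zariski closure of $\theta$ over $\Qb$, and let $Y_1\subsetneq Y_0$ be closed. Suppose that polynomials $P_i\in\Z[X]$ have degree at most $\Delta$ and coefficients bounded by $\exp(\eta)$, where $\eta\geq\Delta\geq 1$, and that their common zeros in $Y_0(\Qb)$ lie in $Y_1$. Then
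$$\max_i\log|P_i(\theta)|_p\geq -c\,\Delta^r\eta,$$
with $c$ depending only on $\theta$ and $Y_1$.
\end{lemma}

\begin{proof}
Choose $\Psi\in\Z[X]$ vanishing on all conjugates of $Y_1$ but not at $\theta$. Append to $\theta$ a $p$-integral coordinate of the form $p^j/\Psi(\theta)$, and let $Y$ be the closure of the new point over $\Q$. The $P_i$ have no common zero on $Y$. We may assume that they are linearly independent, so that there are at most $(\Delta+1)^l$ of them.

Choose integer combinations $Q_0,\dots,Q_r$ of the $P_i$ in turn, so that $Q_j$ vanishes identically on no component of $Y\cap\{Q_0=\dots=Q_{j-1}=0\}$. By B\'ezout's inequality there are at most $\Delta^r\deg Y$ components, and coefficients bounded by this number suffice. Theorem \ref{nss} now gives an integer $\alpha$ with $|\alpha|^{-1}\leq|\alpha|_p\leq\max|P_i(\theta)|_p$ and $\log|\alpha|\leq c\,\Delta^r\eta$.
\end{proof}

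\section{General structures}
Throughout this section $B$ is an abelian variety of dimension $n$ over $K$ with good reduction at $v$.

\subsection{The Frobenius map}
Let $H=H(B)$ be the dual of $H^1_{dR}(B/K)$, and let $F\subset H$ be the kernel of $H\rightarrow\Lie B$. We keep the same letters after extending scalars. By the comparison theorem of Berthelot and Ogus \cite{bo}, the algebra $\End(\bar B)$ acts on $H\otimes K_v$. This extends the action of $\End(B)$, and all traces are rational. The matrix of the Frobenius endomorphism $\varphi\in\End(\bar B)$ is the transpose of the Frobenius matrix on $H^1_{dR}$.

Enlarging $K$ replaces a Frobenius matrix by one of its powers. It is therefore enough to prove our lower bounds after such an enlargement.

\subsection{The universal vector extension}
Let $\pr:E\rightarrow B$ be the universal vector extension \cite{mm}. Its kernel is $F$ and its Lie algebra is $H$. Let $\cV$ be the sheaf on $B$ of functions on $E$ that are affine linear on the fibers. There is an exact sequence
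$$0\rightarrow\cO_B\rightarrow\cV\rightarrow F^\vee\otimes\cO_B\rightarrow0$$
whose connecting map $F^\vee\rightarrow H^1(B,\cO_B)$ is an isomorphism. The functions of degree at most $L$ on the fibers form the sheaf $\Sym^L\cV$. Translations and invariant vector fields preserve this degree filtration. Both $E$ and the exact sequence extend over the abelian scheme $\cB$ that $B$ defines at $v$.

An element $\eta\in H^1_{dR}(B)=H^\vee$ is the same as an invariant $1$-form on $E$. If $\iota_i$ are local sections of $\pr$, then the class of $\eta$ is represented by the \v{C}ech cocycle $(\iota_i^*\eta,\ \eta(\iota_j-\iota_i))$.

\subsection{Subvarieties of the reduction}
Let $C\subset\bar B$ be an abelian subvariety of dimension $a$. We do not assume that it lifts to $B$.

\begin{definition}
Let $W$ be the kernel of the restriction map from $H^1_{dR}(B)\otimes K_v$ to $H^1_{rig}(C/K_v)$, and let $\Lambda\subset H\otimes K_v$ be its annihilator. Put
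$$\rho=a-\dim(\Lambda\cap F).$$
\end{definition}

Thus $\dim\Lambda=2a$. The forms in $W$ that come from regular forms on $B$ make up the space $W_0=(\Lambda+F)^\perp$, of dimension $n-a-\rho$. The image of $W$ in $F^\vee$ has codimension $a-\rho$.

\begin{lemma}\label{admissible}
We have $\rho\geq0$.
\end{lemma}

\begin{proof}
The space $W$ comes from the sub-isocrystal $H^1(\bar B/C)$, whose slopes add up to $n-a$. Since $H^1(B)$ is weakly admissible, $\dim W_0\leq n-a$.
\end{proof}

\begin{lemma}\label{primitive}
For every $\eta\in W$ there is a section $f_\eta$ of $\cV$ over the tube $]C[$ of $C$ in $B$ with $df_\eta=\eta$ and $f_\eta(0)=0$. Its image in $F^\vee\otimes\cO$ is the constant $\eta|_F$.
\end{lemma}

\begin{proof}
The rigid cohomology of $C$ is the de Rham cohomology of $]C[$, and the map defining $W$ is restriction to the tube \cite{berthelot}. On the tube we can therefore write $\iota_i^*\eta=dg_i$ and $\eta(\iota_j-\iota_i)=g_j-g_i$. The functions
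$$x\mapsto g_i(\pr x)+\eta(x-\iota_i(\pr x))$$
agree on overlaps and have differential $\eta$. It remains to subtract a constant.
\end{proof}

\section{The sections $s_{\mu\kappa}$ and the tube of $C$}
We keep the notation of the previous section. We construct many sections on $E$, and then show that rather few congruences force a section to be small along $\Lambda$.

Fix a symmetric very ample line bundle $\cL$ on $B$ and extend it to $\cB$. Choose sections $x_0,\dots,x_n$ of $\cL$ such that $x_0(0)\neq0$ and the ratios $x_i/x_0$, $i\geq1$, are algebraically independent.

\begin{definition}
A \emph{section of type $(D,L)$} is an element of $H^0(B,\cL^D\otimes\Sym^L\cV)$, viewed as a section of $\pr^*\cL^D$ on $E$. Its derivatives at $0$ are by definition those of its quotient by $x_0^D$. We denote by $\Gamma(D,L)$ the lattice $H^0(\cB,\cL^D\otimes\Sym^L\cV)$.
\end{definition}

\subsection{Construction of sections}
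Let $\partial_1,\dots,\partial_{2n}$ be a basis of $H$ whose first $n$ members map to a basis of $\Lie B$. We regard them as invariant vector fields on $E$. If $g_{jj'}$ are transition functions of $\cL$, then the cocycles $\partial_i\log g_{jj'}$ with $i\leq n$ form a basis of $H^1(B,\cO_B)$, because $\cL$ is ample. They become coboundaries in $\cV$. Hence we obtain operators $\nabla_1,\dots,\nabla_n$ on $\pr^*\cL$ which locally have the form
$$\nabla_i=\partial_i+w_i.$$
Here $w_i$ is a local section of $\cV$, and the linear parts of the $w_i$ are constant and form a basis of $F^\vee$.

\begin{definition}
For multi-indices with $|\mu|=D$ and $|\kappa|\leq L$ let
$$s_{\mu\kappa}=x_0^{\mu_0}\cdots x_n^{\mu_n}\cdot\nabla_1^{\kappa_1}\cdots\nabla_n^{\kappa_n}x_0.$$
\end{definition}

These sections have type $(D+1,L)$. The part of $s_{\mu\kappa}$ of top degree on the fibers is $x^\mu x_0w^\kappa$, so they are linearly independent. There are at least $(DL)^n/n!^2$ of them. The $x_i$ and the $\nabla_i$ become integral on a finite cover of $\cB$ after multiplication by a fixed power of $p$. So if $D\leq L$, a factor $p^{O(L)}$ brings all the $s_{\mu\kappa}$ into $\Gamma(D+1,L)$.

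Choose generators $u_1,\dots,u_l$ for the coordinate ring of the affine variety $\pr^{-1}\{x_0\neq0\}$ as a $\Q$-algebra. We scale them so that the algebraic numbers $\gamma_i=u_i(0)$ are $p$-integral.

\begin{lemma}\label{heights}
Fix $c_1$. Let $1\leq D\leq L$ with $L\geq 2$, and let $s$ be a combination of the $s_{\mu\kappa}$ with integer coefficients bounded by $\exp(L)$. Put $\xi_i=\sum_j\theta_{ij}\partial_j$ for $1\leq i\leq 2a$, with indeterminates $\theta_{ij}$. For $|\tau|\leq c_1L$, a non-zero integer multiple of $\xi^\tau s(0)$ is equal to $P_\tau(\theta_{ij},\gamma)$, where $P_\tau$ has degree $O(L)$ and integer coefficients bounded by $\exp(O(L\log L))$.
\end{lemma}

\begin{proof}
Trivialize $\cL$ by $x_0$. The functions $x_i/x_0$, $w_i$ and $\partial_ju_i$ are fixed polynomials in $u$ with rational coefficients. The function $\xi^\tau(s_{\mu\kappa}/x_0^{D+1})$ is obtained from $1$ by $O(L)$ applications of operators $\partial_i+w_i$, $x_i/x_0$ and $\xi_i$. Each application raises the degree by a bounded amount, multiplies the denominator by a fixed integer, and multiplies the sum of the absolute values of the coefficients by $O(L)$.
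\end{proof}

\subsection{Counting congruences}
Let $\pi$ be a uniformizer of $K_v$, let $\varpi^2=\pi$, and let $O$ be the ring of integers of $K_v(\varpi)$. Locally on $\cB$, choose functions $y_1,\dots,y_{n-a}$ lifting generators of the ideal of $C$ in $\bar B$. Adjoining the $y_i/\varpi$ to $\cO_\cB\otimes O$ defines a smooth $O$-scheme $\cB'$, the dilatation of $\cB\otimes O$ along $C$.

The ideal $I=(\varpi,y_1/\varpi,\dots,y_{n-a}/\varpi)$ does not depend on the choice of the $y_i$. Indeed they are defined over the integers of $K_v$, and changing $y_i$ by a multiple of $\pi$ changes $y_i/\varpi$ by a multiple of $\varpi$. The subscheme of $\cB'$ defined by $I$ is a copy of $C$.

\begin{definition}
A coherent sheaf on $\cB'$ is \emph{unipotent} if it has a finite filtration whose quotients are isomorphic to $\cO_C$. The number of quotients, which is the length of the stalk at the generic point of $C$, is its \emph{length}.
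\end{definition}

\begin{lemma}\label{unipotent}
Kernels, images and cokernels of maps between unipotent sheaves are unipotent. The sheaves $\Sym^L\cV\otimes\cO_{\cB'}/I^Z$ are unipotent.
\end{lemma}

\begin{proof}
Every non-zero endomorphism of $\cO_C$ is an isomorphism, since $C$ is complete. The first claim follows from this by induction on the lengths, and is a case of \cite[\S1.2]{ringel}.

The ideal $I$ is locally generated by a regular sequence, so $I^j/I^{j+1}=\Sym^j(I/I^2)$. The bundle $I/I^2$ is an extension of the conormal bundle of $C$ in $\bar B$ by $\cO_C\cdot\varpi$, and this conormal bundle is trivial. Finally, $\Sym^L\cV$ is a successive extension of trivial line bundles.
\end{proof}

\begin{theorem}\label{count}
Let $\xi_1,\dots,\xi_{2a}$ be a basis of $\Lambda$, multiplied by a sufficiently large power of $p$. For integers $1\leq D\leq 2L$ and $Z\geq L$ there is a subgroup $\Gamma'\subset\Gamma(D,L)$ with
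$$\log[\Gamma(D,L):\Gamma']\leq c\,D^aL^{a-\rho}Z^{\rho+1}$$
such that $|\xi^\tau s(0)|_p\leq|\varpi|_p^Z$ for all $s\in\Gamma'$ and all $\tau$. The constant $c$ is independent of $D$, $L$ and $Z$.
\end{theorem}

\begin{proof}
The generic fiber of the $\varpi$-adic completion of $\cB'$ is a quasi-compact open subset of $]C[$. We can therefore choose a basis of $W$, containing a basis of $W_0$, for which the $f_\eta$ of Lemma \ref{primitive} are sections of $\cV$ over this completion. Below $\eta$ runs through this basis. For $\eta\in W_0$ the section $f_\eta$ is an ordinary function.

Let $Z'\geq1$. Define $\cM$ to be the quotient of $\Sym^L\cV\otimes\cO_{\cB'}/I^{Z'}$ by the images of $f_\eta\Sym^{L-1}\cV$ for all $\eta$, and of $f_\eta\Sym^L\cV$ for $\eta\in W_0$. By Lemma \ref{unipotent}, all the sheaves $\varpi^j\cM$ are unipotent. We claim that there is a constant $b$ with
\begin{equation}\label{length}
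\operatorname{length}(\varpi^{bL}\cM)=O(L^{a-\rho}Z'^{\,\rho+1}).
\end{equation}

Let $R$ be the completed local ring of $\cB'$ at the generic point of $C$. It is regular of dimension $n-a+1$, with maximal ideal $IR$. Let $R_1$ be its quotient by the $f_\eta$ with $\eta\in W_0$, and let $R_2$ be the quotient of $R_1$ by its $\varpi$-power torsion. This torsion is killed by some $\varpi^{b_1}$.

We first bound the dimension of $R_2$. The invariant vector fields of $\cB$, multiplied by $\varpi$, act on $R$. Applying them to the $n-a-\rho$ functions $f_\eta$, $\eta\in W_0$, gives a constant matrix of rank $n-a-\rho$. So if a prime $\mathfrak{q}$ contains these functions but not $\varpi$, they are linearly independent in $\mathfrak{q}R_{\mathfrak q}/\mathfrak{q}^2R_{\mathfrak q}$, and $\mathfrak q$ has height at least $n-a-\rho$. Hence $\dim R_2\leq\rho+1$. By the Hilbert-Samuel theorem, $R_2/I^{Z'}R_2$ has length $O(Z'^{\,\rho+1})$.

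Next, the linear parts of the $f_\eta$ are constants that span a subspace of codimension $a-\rho$ in $F^\vee$. So there are elements $w'_1,\dots,w'_{a-\rho}$ of $\cV\otimes R$ and a constant $b_2$ such that
$$\varpi^{b_2}(\cV\otimes R)\subset R+\sum Rw'_i+\sum Rf_\eta.$$
It follows that $\varpi^{b_2L}(\cM\otimes R)$ lies in the $R_1$-module generated by the monomials of degree at most $L$ in the $w'_i$. Therefore $\varpi^{b_1+b_2L}(\cM\otimes R)$ is a subquotient of a sum of $(L+1)^{a-\rho}$ copies of $R_2/I^{Z'}R_2$. This proves (\ref{length}) with $b=b_1+b_2$.

Let $\Gamma'$ be the kernel of the map
$$\Gamma(D,L)\rightarrow H^0(\cB',\cL^D\otimes\varpi^{bL}\cM),\qquad s\mapsto\varpi^{bL}s.$$
Since $h^0(C,\cL^D)=O(D^a)$, the logarithm of its index is $O(D^aL^{a-\rho}Z'^{\,\rho+1})$.

If the $\xi_i$ are small enough, then $\exp_E(\sum T_i\xi_i)$ is a point of the integral model of $E$ over the Tate algebra $O\langle T_1,\dots,T_{2a}\rangle$, and it is congruent to $0$ modulo $p$. Its image in $\cB$ lifts to $\cB'$, and $I$ pulls back into $(\varpi)$. Each $f_\eta$ pulls back to $0$, because $f_\eta(0)=0$ and $\eta(\xi_i)=0$. We may also assume that $x_0$ pulls back to $\varpi^{b_3}$ times a generator of $\cL$. For $s\in\Gamma'$ the pull-back of $s/x_0^D$ is thus divisible by $\varpi^{Z'-bL-b_3D}$. Taking $Z'=Z+bL+b_3D$, which is $O(Z)$, finishes the proof.
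\end{proof}

\section{The defect $\varepsilon$ and the transcendence degree}
Now let $A$ be an abelian variety over $K$ with good reduction at $v$. Let
$$z\in\End(A)\otimes\Qb,\qquad e\in\End(\bar A)\otimes\Qb$$
be idempotents such that $z$ is primitive and $ez=ze=e$. Denote their ranks on $H(A)\otimes\Qp$ by $N$ and $\lambda$. We assume throughout this section that
$$N/2\leq\lambda<N.$$
Choose a number field $M$ that contains the coefficients of $z$ and $e$. Each embedding $\sigma:M\rightarrow\Qb$ gives conjugate idempotents $z^\sigma$ and $e^\sigma$. Their ranks are again $N$ and $\lambda$, since traces of endomorphisms are rational.

\begin{definition}
The \emph{defect} of $e$ is
$$\varepsilon=\frac{1}{[M:\Q]}\sum_\sigma\Big(\lambda-2\dim\big(e^\sigma H(A)\cap F\big)\Big).$$
We denote by $r$ the transcendence degree of the collection of subspaces $e^\sigma H(A)$.
\end{definition}

Neither number depends on $M$. Suitable multiples of $z$ and $e$ act on $A\otimes\cO_M$ and on its reduction, respectively. Let $B$ and $C\subset\bar B$ be their images. In the notation of the previous sections we have
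$$H=\bigoplus_\sigma z^\sigma H(A),\qquad\Lambda=\bigoplus_\sigma e^\sigma H(A),$$
where the first decomposition is defined over $\Qb$. Consequently
\begin{equation}\label{dictionary}
(2n,\,2a,\,2\rho)=[M:\Q]\cdot(N,\,\lambda,\,\varepsilon).
\end{equation}

Let $\xi_i=\sum\theta_{ij}\partial_j$ be the reduced echelon basis of $\Lambda$, multiplied by a large power of $p$. The point $\theta=(\theta_{ij},\gamma)$ is $p$-integral and has transcendence degree $r$. Let $Y_0$ be its closure over $\Qb$. Every $\theta'\in Y_0(\Qb)$ has the same coordinates $\gamma$, and gives vectors $\xi'_i$ spanning a subspace $\Lambda'\subset H$. We need a zero estimate that is uniform in $\theta'$.

\begin{lemma}\label{semistable}
There is a closed subset $Y_1\subsetneq Y_0$ such that, for $\theta'\notin Y_1$, we have $\dim\Lambda'=2a$ and
$$\dim(\Lambda'\cap H(B'))\leq\frac{a}{n}\dim H(B')$$
for every abelian subvariety $B'\subset B$. The same inequalities hold for $\Lambda$.
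\end{lemma}

\begin{proof}
Each $H(B')$ has the form $\mathfrak aH$ for a right ideal $\mathfrak a$ of the semisimple algebra $\mathfrak E=\End(B)\otimes\Qb$. The right ideals are parametrized by a projective variety over $\Qb$, and $\mathfrak a\mapsto\mathfrak aH$ is a morphism to a union of Grassmannians. Hence the $2a$-dimensional subspaces $\Lambda'$ that satisfy
\begin{equation}\label{unstable}
\dim(\Lambda'\cap\mathfrak aH)>\frac an\dim\mathfrak aH
\end{equation}
for some $\mathfrak a$ form a closed set defined over $\Qb$. We have to show that $\Lambda$ is not in it.

Otherwise the ideals over $\Qp$ that satisfy (\ref{unstable}) for $\Lambda$ form a non-empty projective variety. The torus $(M\otimes\Qp)^\times$ preserves $\Lambda$, so it acts on this variety by left multiplication and has a fixed point $\mathfrak a$. The minimal idempotents $1_\sigma$ of $M\otimes\Qb$ are primitive in $\mathfrak E$, because
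$$1_\sigma\mathfrak E1_\sigma=z^\sigma(\End(A)\otimes\Qb)z^\sigma=\Qb.$$
Thus $\mathfrak a$ is generated by some of the $1_\sigma$, and $\mathfrak aH$ is a sum of some of the spaces $z^\sigma H(A)$. For such a sum the two sides of (\ref{unstable}) are equal, which is a contradiction.
\end{proof}

From now on $L$ is a large integer and
$$D=\lceil L^{2a/n-1}\rceil.$$
Since $1/2\leq a/n<1$, we have $1\leq D\leq L$ and $L^{2a/n}\leq DL\leq 2L^{2a/n}$.

\begin{lemma}\label{nonvanishing}
After enlarging $Y_1\subsetneq Y_0$, there is a constant $c_1$ with the following property for all large $L$. If $\theta'\in Y_0(\Qb)\setminus Y_1$ and $s\neq0$ has type $(D+1,L)$, then some derivative of $s$ along $\Lambda'$ of order at most $c_1L$ is non-zero at $0$.
\end{lemma}

\begin{proof}
Embed $E\subset\mathbb P(\cV)$ in projective space by $\cO(1)\otimes\cL^j$, for a fixed large $j$. Suppose that all derivatives of $s$ along $\Lambda'$ of order at most $2nT$ vanish at $0$.

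Put $\ell=\lfloor\sqrt{L/D}\rfloor$, so that $\ell^2(D+1)\leq2L$ and $\ell^2\geq L/4D$. The pull-back of $s$ under multiplication by $\ell$ on $E$ has type $(\ell^2(D+1),L)$. After multiplication by a power of $x_0$ it is given by a form of degree $2L$. It vanishes along $\Lambda'$, to the same order as $s$, at every point of $E[\ell]$. Let $G'$ be the subgroup provided by Theorem \ref{zero} for $\Sigma=E[\ell]$.

Let $B'=\pr(G')$, and let $n''$ be its codimension in $B$. The group $G'$ is a vector extension of $B'$, so it contains the image of the universal one. Hence $H(B')\subset\Lie G'\subset H(B')+F$. In particular $n''\geq1$, and $u=\dim\Lie G'/H(B')$ is at most $n''$. The codimension of $G'$ is $2n''-u$, and $\Sigma$ has at least $\ell^{2n''}$ classes modulo $G'$. Lemma \ref{semistable} gives
$$\nu+u\geq2an''/n.$$
The inequality of Theorem \ref{zero} therefore implies
$$T^\nu L^u\deg G'\leq c'(DL)^{n''}\leq c''L^{\nu+u},$$
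with constants that depend only on the embedded group $E$.

Take $T=(\lceil c''\rceil+1)L$. Then $\nu=0$ and $\deg G'\leq c''$. It follows that $u\geq 2an''/n\geq n''$, so $G'=\pr^{-1}(B')$ and
\begin{equation}\label{vertical}
\Lambda'\subset H(B')+F.
\end{equation}
The Chern classes of $\cV$ vanish, so the degree of $\pr^{-1}(B')$ is at least the $\cL$-degree of $B'$. Thus $B'$ belongs to a finite set that is independent of $L$ and $\theta'$.

For each $B'\neq B$, condition (\ref{vertical}) is closed, and it fails for $\Lambda$. Indeed the image of $\Lambda$ in $H(B/B')$ is non-zero by Lemma \ref{semistable}, and so is not contained in $F$ by Lemma \ref{admissible}, applied to the image of $C$. We add these finitely many closed sets to $Y_1$.
\end{proof}

\begin{theorem}\label{inequality}
With the notation and assumptions of this section,
$$\varepsilon\, r\geq\frac{2\lambda(N-\lambda)}{N}.$$
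\end{theorem}

\begin{proof}
Consider the combinations of the $s_{\mu\kappa}$ with integer coefficients between $0$ and $\exp(L)$. The logarithm of their number is at least $L(DL)^n/n!^2$. Let
$$Z=\left\lfloor c_2L\,(DL)^{(n-a)/(\rho+1)}\right\rfloor,$$
so that $D^aL^{a-\rho}Z^{\rho+1}\leq c_2^{\rho+1}L(DL)^n$. If $c_2>0$ is small enough, then Theorem \ref{count} and the box principle give a non-zero combination $s$, with coefficients bounded by $\exp(L)$, such that $p^{O(L)}s$ lies in the subgroup $\Gamma'$ of $\Gamma(D+1,L)$.

Let $P_\tau$, $|\tau|\leq c_1L$, be the polynomials that Lemma \ref{heights} attaches to $s$. Then
$$\log|P_\tau(\theta)|_p\leq Z\log|\varpi|_p+O(L).$$
By Lemma \ref{nonvanishing} their common zeros on $Y_0$ lie in $Y_1$. So Lemma \ref{liouville} gives $Z=O(L^{r+1}\log L)$. Letting $L$ tend to infinity we obtain
$$(\rho+1)\,r\geq\frac{2a(n-a)}{n}.$$
By (\ref{dictionary}) this says that
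$$\left(\varepsilon+\frac{2}{[M:\Q]}\right)r\geq\frac{2\lambda(N-\lambda)}{N}.$$
The degree of $M$ can be taken as large as we like, and the theorem follows.
\end{proof}

\section{Lower bounds for the Frobenius matrix}
It remains to find idempotents of small defect. We will use spectral projectors of $\varphi$. Their images, and those of all their conjugates, are defined over the algebraic closure of the field generated by the entries of the Frobenius matrix.

\subsection{Spin type}
Let $V$ be a polarized rational Hodge structure of weight $0$ with Hodge numbers $(1,m-2,1)$, where $m\geq3$. We say that $A/K$ has \emph{spin type} if $A_{\mathbb C}$ is the Kuga-Satake variety of such a $V$ and the Hodge group of $V$ is $SO(V)$. Thus $H_1(A_{\mathbb C},\Q)$ is the Clifford algebra $\Cl(V)$, on which $V$ acts by left multiplication \cite{deligneK3}. The Hodge group of $A$ is $\operatorname{Spin}(V)$, so $\End(A)$ is the commutant of $\Cl^+(V)$.

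Hodge classes on abelian varieties are absolute \cite{deligneAH} and compatible with the $p$-adic comparison isomorphism \cite{blasius}. After enlarging $K$ we thus obtain a quadratic space of endomorphisms of $H=H(A)$, defined over $K$ and normalized by $\varphi$. We denote it again by $V$. The Hodge filtration is given by
$$F=\ker\omega,$$
where the isotropic vector $\omega$ spans the top step of the Hodge filtration of $V$. Since $\varphi$ commutes with $\End(A)$, it lies in $\Cl^+(V)\otimes K_v$, and hence in $\operatorname{GSpin}(V)$. Let $g\in SO(V)(K_v)$ be its image.

We begin with a computation over $\Qp$. Let $1\leq h<m/2$. Suppose that $U,U^*\subset V$ are isotropic subspaces of dimension $h$ in duality, with bases satisfying $u_iu_j^*+u_j^*u_i=\delta_{ij}$. The elements $n_i=u_iu_i^*$ are commuting idempotents of $\Cl^+(V)$, and their sum depends only on $U$ and $U^*$.

\begin{definition}
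For a $\Cl^+(V)$-submodule $S\subset H$, let $S_{\leq k}$ be the sum of the eigenspaces of $n_1+\dots+n_h$ on $S$ with eigenvalue at most $k$.
\end{definition}

\begin{lemma}\label{ball}
Let $N=\dim S$. Then $\dim S_{\leq k}=2^{-h}N\sum_{j\leq k}\binom hj$ and
$$\dim S_{\leq k}-2\dim(S_{\leq k}\cap\ker\omega)\leq2^{-h}N\binom{h-1}{k}.$$
\end{lemma}

\begin{proof}
The space $V'=(U\oplus U^*)^\perp$ is non-zero. Let $y\in V'$ be anisotropic. Conjugation by the even element $(u_i+u_i^*)y$ exchanges $n_i$ with $1-n_i$ and fixes the other $n_j$. So the $2^h$ joint eigenspaces of the $n_i$ on $S$ have equal dimension, which gives the first claim.

The dimension of $S_{\leq k}\cap\ker\omega$ is upper semicontinuous in $\omega$, and the isotropic cone is irreducible. It is therefore enough to prove the inequality for a general isotropic $\omega$. Its components in $U$ and $U^*$ then pair non-trivially. After changing the dual bases we may assume that $\omega$ lies in $V_1=\langle u_1,u_1^*\rangle\oplus V'$.

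Let $S[j]$ be the eigenspace of $n_2+\dots+n_h$ on $S$ with eigenvalue $j$. It is a module over $\Cl^+(V_1)$. Choose an isotropic $\omega'\in V_1$ with $\omega\omega'+\omega'\omega=1$. Then $\omega\omega'$ is an idempotent with image $\ker\omega$. Since $\dim V_1\geq3$, it is conjugate under $\operatorname{Spin}(V_1)$ to $\omega'\omega=1-\omega\omega'$. Hence $\ker\omega$ meets each $S[j]$ in exactly half of its dimension.

Finally, $S_{\leq k}$ is the direct sum of the $S[j]$ with $j<k$ and of $S[k]\cap\ker n_1$. The last space has dimension $2^{-h}N\binom{h-1}{k}$.
\end{proof}

\begin{theorem}\label{spin}
Let $A$ have spin type and good reduction at $v$. Suppose that the eigenvalues of $g$ other than roots of unity, listed with multiplicity, are $\alpha_1^{\pm1},\dots,\alpha_t^{\pm1}$, where $t\geq1$ and the $\alpha_i$ are multiplicatively independent. Let $h=\min\{t,\lfloor(m-1)/2\rfloor\}$. Then at least $\beta(h)$ entries of the matrix of $g$ are algebraically independent, and the same is true for $\varphi$.
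\end{theorem}

\begin{proof}
After enlarging $K$ the remaining eigenvalues of $g$ are equal to $1$. The element $g$ is semisimple because $\varphi$ is. Choose dual eigenvectors $u_i$ and $u_i^*$ for $\alpha_i$ and $\alpha_i^{-1}$. An element of $\operatorname{GSpin}(V)$ is determined up to a scalar by its image in $SO(V)$, so
$$\varphi=\alpha_0\prod_{i=1}^t\big(\alpha_iu_iu_i^*+u_i^*u_i\big)$$
for some scalar $\alpha_0$. The eigenvalues of $\varphi$ are the numbers $\alpha_I=\alpha_0\prod_{i\in I}\alpha_i$ with $I\subset\{1,\dots,t\}$. Its eigenspaces are defined over the algebraic closure of the field generated by the entries of $g$.

Let $k=\lfloor h/2\rfloor$. For subsets $I_0,J\subset\{1,\dots,t\}$ with $|J|=h$, consider the set of eigenvalues
$$\Xi(I_0,J)=\{\alpha_I:\ |(I\triangle I_0)\cap J|\leq k\}.$$
In the vector space $\Qb^\times\otimes\Q$ the $\alpha_I$ are the vertices of a parallelotope of dimension $t$. The Galois group acts linearly on this space and permutes the vertices, since $\varphi$ has a rational characteristic polynomial. It therefore acts by symmetries of the cube, that is, by permutations of $\{1,\dots,t\}$ followed by maps $I\mapsto I\triangle I_1$. So it permutes the sets $\Xi(I_0,J)$.

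Let $z\in\End(A)\otimes\Qb$ be a primitive idempotent, and let $e$ be the product of $z$ with the spectral projector of $\varphi$ for one of these sets. Then each $e^\sigma$ is the product of $z^\sigma$ with the projector for some $\Xi(I_0,J)$. Hence $e^\sigma H=S_{\leq k}$, where $S=z^\sigma H$ and $U$ is spanned by the $u_i$ with $i\in J\setminus I_0$ and the $u_i^*$ with $i\in J\cap I_0$. The space $U^*$ is spanned by the dual vectors. By Lemma \ref{ball},
$$\frac\lambda N=2^{-h}\sum_{j\leq k}\binom hj,\qquad\frac\varepsilon N\leq2^{-h}\binom{h-1}{k}=\frac b2,$$
with $b$ as in (\ref{beta}). The ratio $\lambda/N$ is $1/2$ for odd $h$, and $(1+b)/2<1$ for even $h$. Theorem \ref{inequality} applies and gives
$$r\geq\frac4b\cdot\frac\lambda N\left(1-\frac\lambda N\right)=\beta(h).$$
This proves the claim for $g$. The entries of $g$ are rational functions over $K$ of those of $\varphi$, so the claim for $\varphi$ follows.
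\end{proof}

\subsection{K3 surfaces}
Let $X/K$ be a K3 surface with a smooth projective model at $v$, and let $q$ be the size of the residue field. We denote by $\Phi$ the $q$-power Frobenius map on $H^2_{dR}(X/K)\otimes K_v$.

\begin{theorem}\label{k3}
Suppose that the rational transcendental lattice of $X_{\mathbb C}$ has rank $m$ and that its algebra of Hodge endomorphisms is $\Q$. Suppose that $\bar X$ is ordinary, with geometric Picard number $22-2t$. Let $h=\min\{t,\lfloor(m-1)/2\rfloor\}$. Then, in any basis of $H^2_{dR}(X/K)$, at least $\beta(h)$ entries of the matrix of $\Phi$ are algebraically independent over $\Q$. Explicitly:
$$\begin{array}{c|cccc}
h & 1 & 2,3 & 4,5,6 & 7,8,9,10\\ \hline
\lceil\beta(h)\rceil & 1 & 2 & 3 & 4
\end{array}$$
\end{theorem}

\begin{proof}
Let $V\subset H^2(X_{\mathbb C},\Q(1))$ be the transcendental part. We have $m\geq3$, since in rank $2$ there is complex multiplication. The Hodge group of $V$ is $SO(V)$ by Zarhin's theorem \cite{zarhinH}. After enlarging $K$, its Kuga-Satake variety $A$ is defined over $K$ and has good reduction at $v$ \cite{deligneK3, andreKS}. The Kuga-Satake correspondence is motivated \cite{andreKS}. So it is defined over a number field in de Rham cohomology and is compatible with the crystalline comparison isomorphism (see also \cite{mp}). It therefore identifies $g^{-1}$ with the restriction of $\Phi/q$ to $V$.\footnote{The inverse appears because $\varphi$ acts covariantly on $H(A)$.}

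We check the hypothesis of Theorem \ref{spin} by the argument of \cite{zarhinO}. The eigenvalues of $\Phi/q$ are permuted by the Galois group, have complex absolute value $1$, and are units away from $p$. As $\bar X$ is ordinary, exactly one of them, counted with multiplicity, has negative valuation. Call it $\alpha$. All the others except $\alpha^{-1}$ have valuation $0$.

By Kronecker's theorem, an eigenvalue that is not a root of unity has a conjugate of negative valuation. It is thus conjugate to $\alpha$, and in particular it is simple. By the Tate conjecture for ordinary K3 surfaces \cite{nygaard} there are $2t$ such eigenvalues $\alpha_1^{\pm1},\dots,\alpha_t^{\pm1}$. All of them occur on $V$, since the orthogonal complement of $V$ is spanned by divisor classes. For each $i$, some conjugate of our valuation is non-zero on $\alpha_i$ and zero on every $\alpha_j$ with $j\neq i$. So the $\alpha_i$ are multiplicatively independent, and Theorem \ref{spin} applies.
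\end{proof}

\begin{cor}
Let $X/K$ be a K3 surface whose transcendental Hodge structure has endomorphism algebra $\Q$. After a finite extension of $K$ there is a set of places of density one at which the Frobenius matrix has at least two, three or four algebraically independent entries, if the geometric Picard number of $X$ is at most $17$, $13$ or $7$ respectively.
\end{cor}

\begin{proof}
After a finite extension, the ordinary places have density one by \cite{bz}. So do the places with $t=\lfloor m/2\rfloor$, by \cite[Theorem 1]{charles}. At the places with both properties $h=\lfloor(m-1)/2\rfloor$.
\end{proof}

\subsection{Unitary type}
Suppose now that $\End(A)$ is a CM field of degree $2d$, acting over $K$. Then $H(A)$ is the sum of $2d$ eigenspaces $H_\tau$ of a common dimension $N$, and $\dim A=dN$. Put $F_\tau=F\cap H_\tau$, so that $\dim F_\tau+\dim F_{\bar\tau}=N$. Let
$$\delta=\sum_{\{\tau,\bar\tau\}}\min\{\dim F_\tau,\dim F_{\bar\tau}\}.$$
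We have $\delta=1$ when the signature is $(N-1,1)$ at one infinite place and definite at the others.

\begin{theorem}\label{unitary}
Let $N\geq2$. If $A$ has good reduction at $v$ and $\varphi$ has distinct eigenvalues on some $H_\tau$, then at least
$$\frac{2d}{\delta N}\left\lfloor\frac{N^2}{4}\right\rfloor$$
entries of the Frobenius matrix of $A$ are algebraically independent. For even $N$ this number is $\dim A/2\delta$.
\end{theorem}

\begin{proof}
Let $z$ be the projector onto $H_\tau$, and let $e$ be the projector onto $\lambda=\lceil N/2\rceil$ of the eigenlines in it. The conjugates $z^\sigma$ run equally often through the projectors onto the $2d$ eigenspaces. Consider a pair $\tau',\bar\tau'$ with $j=\dim F_{\tau'}\leq\dim F_{\bar\tau'}$. A $\lambda$-dimensional subspace of $H_{\bar\tau'}$ meets $F$ in dimension at least $\lambda-j$. So two conjugates of $e$, one in each of these eigenspaces, together contribute at most $2\lambda-2(\lambda-j)=2j$ to the sum that defines $\varepsilon$. Hence $\varepsilon\leq\delta/d$. Theorem \ref{inequality} shows that $\delta>0$ and gives the bound.
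\end{proof}

\begin{remark}
Examples with $d=\delta=1$ exist for every $N\geq3$. By Hilbert irreducibility \cite[\S10.6]{serre}, the universal family of signature $(N-1,1)$ has fibers over number fields whose $\ell$-adic Galois image contains an open subgroup of the special unitary group. Such a fiber has no extra endomorphisms, and by Chebotarev's theorem the condition on $\varphi$ holds at a set of places of density one. For the fivefold of signature $(4,1)$ attached to a cubic surface \cite{act}, the theorem gives three algebraically independent entries whenever its hypotheses hold.
\end{remark}

The square root in the growth of $\beta(h)$ comes from the size of the middle layer of the cube. The period conjecture predicts a transcendence degree that is quadratic in $m$, and likewise in $N$. We do not know how to reach even a linear bound for spin type at ordinary places.

\end{document}
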